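# Computing crossing numbers with forbidden geometric patterns

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many variants of the crossing number are fixed-parameter tractable, and several general frameworks explain why. These frameworks are topological: they cannot tell a drawing from its image under a homeomorphism. Hamm, Klute and Parada gave one based on forbidden crossing patterns and asked for the parameterized complexity of the rectilinear crossing number. We extend the pattern approach to geometry. Fix an integer $k$ and any set, finite or not, of forbidden geometric configurations of crossing edges. We show that one can decide in quadratic time whether a connected graph has a drawing with at most $k$ crossings and bends that avoids this set. A fixed subgraph may be predrawn with exact coordinates. In particular, the rectilinear crossing number is non-uniformly fixed-parameter tractable.

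## 1 Introduction

The *crossing number* $\operatorname{cr}(G)$ is the least number of crossings in a drawing of the graph $G$. Computing it is NP-hard [13], but Grohe [16] showed that $\operatorname{cr}(G)\le k$ can be decided in quadratic time for every fixed $k$. The running time has since been lowered to $2^{O(k\log k)}n$ [19].

Recent work treats whole families of crossing numbers at once. Münch and Rutter [21] forbid combinatorial patterns of crossings. Hamm, Klute and Parada [18] forbid topological patterns and, building on [17], allow a partial predrawing. Colin de Verdière and Hliněný [9] obtain linear-time algorithms for very general classes of drawings on surfaces. In all three frameworks, the admissible drawings are closed under homeomorphisms.

This excludes the *rectilinear crossing number* $\overline{\operatorname{cr}}(G)$, for which edges must be straight. Deciding it is $\exists\mathbb R$-complete [5], and it is unbounded already on graphs with $\operatorname{cr}(G)=4$ [6]. Its parameterized complexity is the main question left open in [18]. To our knowledge, no polynomial-time algorithm was known even for $\overline{\operatorname{cr}}(G)\le 4$. Guessing the crossings is not enough, because one must still straighten a drawing with $n$ vertices. Thomassen [25] characterized when this is possible if each edge is crossed at most once. Firbas [12] used that characterization in parameterized algorithms for geometric 1-planarity.

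Geometry also makes drawing extension harder. Extending a straight-line drawing without crossings is NP-hard [22], and W[1]-hard in the number of missing edges [18]. A close variant is $\exists\mathbb R$-complete [20].

**Contribution.** We introduce *geometric crossing patterns*, which are concrete drawings rather than homeomorphism types. For every set of such patterns and every $k$, we decide in quadratic time whether a connected graph has a pattern-free drawing with at most $k$ crossings and bends (Theorem 3). The set may be infinite and needs no closure property. Thus it can prescribe straightness, crossing angles, or the exact drawing of a fixed subgraph.

As a consequence, $\overline{\operatorname{cr}}(G)\le k$ can be decided in time $O(n^2)$ for every fixed $k$. This answers the question of [18] in the non-uniform sense: we prove that the algorithm exists for each $k$, but do not compute it from $k$. Remark 5 compares the scope of the two frameworks.

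**Algorithm overview.** The main step removes the geometry. If a planar graph contains a straight-line triangulation as a minor, it inherits a straight-line drawing in which designated vertices keep their exact positions. By the Graph Minor Theorem [24], finitely many triangulations then account for all solutions. It remains to decide whether some planarization of $G$ has a planar *supergraph* containing one of them as a rooted minor.

For this we first reduce the treewidth, as in [16, 18]. We cannot then simply apply Courcelle's theorem, since the supergraph may have arbitrarily many new vertices and the embedding is unknown. Instead we show that, after some pruning, small separations of $G$ extend to small separations of a suitable supergraph. This lets us replace parts of $G$ by smaller equivalent ones.

Several ingredients come from earlier work. Undoing contractions in a drawing is a classical way to prove Fáry's theorem [11]. That triangulations are well-quasi-ordered by contraction appears in [10]. Completing a graph with a *fixed* embedding so that it contains a given pattern was studied in [1, 8]. Pruning components at small separators is used in [4, 12]. Our replacement step follows the graph reduction method of [2], using the folios of [23].

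**Outline.** Section 2 fixes notation. Section 3 states the main theorem and its consequences. Section 4 translates the problem into one about rooted minors, which Sections 5 and 6 solve. Section 7 lists open problems.

## 2 Preliminaries

Graphs are finite and simple, and $n=|V(G)|$. Vertices and edges of input graphs may carry colors from a fixed finite set.

In a *drawing*, vertices are distinct points of $\mathbb R^2$ and edges are simple polygonal arcs that pass through no other vertex. Two edges share finitely many interior points and cross properly in each of them. No three edges share an interior point. A point is *singular* if it is a crossing or a bend, and an edge is *plain* if it contains no singular point. A drawing with $k$ singular points has at most $2k$ non-plain edges. The *planarization* $\mathcal D^\times$ of a drawing $\mathcal D$ has a new vertex at every singular point. It is a crossing-free straight-line drawing.

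*Plane* graphs are embedded on the sphere. A *triangulation* is a maximal planar graph with at least four vertices. It is 3-connected, so its embedding is unique up to reflection. By Fáry's theorem it has a crossing-free straight-line drawing with any chosen outer face.

A *model* of a graph $H$ in a graph $T$ is a family of disjoint, nonempty, connected *branch sets* $V_x\subseteq V(T)$, $x\in V(H)$, such that $V_x$ and $V_y$ are adjacent whenever $xy\in E(H)$. It is *rooted* at $R\subseteq V(H)\cap V(T)$ if $r\in V_r$ for all $r\in R$.

**Theorem 1** (see [16]). *Fix integers $k$ and $r$.*

(a) *In time $O(n^2)$ one can find a drawing of a given graph with at most $k$ crossings, or report that none exists.*

(b) *There are an integer $w$ and a linear-time algorithm that either correctly reports that a given graph has treewidth at most $w$, or finds in it a subdivided hexagonal grid of radius $r$.*

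A *railed annulus* in a plane graph consists of disjoint cycles $C_1,\dots,C_r$ bounding closed discs $\Delta_1\supset\dots\supset\Delta_r$, together with disjoint paths $P_1,\dots,P_q$ from $C_1$ to $C_r$. These paths, the *rails*, are numbered in cyclic order, and each meets each cycle in a nonempty path. We use the following special case of the model combing theorem of Golovach, Stamoulis and Thilikos.

**Theorem 2** ([15], see also [14]). *For every $g$ there are $t$ and $m$ with the following property. Let a plane graph $T$ contain a railed annulus with $2m+1$ cycles and at least $2t$ rails. Let $M\subseteq T$ be a subdivision of a graph with at most $g$ edges, with no branch vertex in the closed annulus between $C_1$ and $C_{2m+1}$. Then $T$ contains a subdivision of the same graph, with the same branch vertices, that meets the closed annulus between $C_m$ and $C_{m+2}$ only within $P_1\cup\dots\cup P_t$.*

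### 2.1 Problem Definitions

A parameterized problem is *non-uniformly fixed-parameter tractable* if, for some constant $c$, every value of the parameter admits an $O(n^c)$-time algorithm. Our two main applications are the following.

> **Rectilinear Crossing Number**
> **Input:** A graph $G$ and an integer $k$.
> **Parameter:** $k$.
> **Question:** Is $\overline{\operatorname{cr}}(G)\le k$?

> **Partially Predrawn Rectilinear Crossing Number**
> **Input:** A connected graph $G$, a straight-line drawing $\Gamma$ of a subgraph $F$, and an integer $k$.
> **Parameter:** $(k,\Gamma)$.
> **Question:** Does some straight-line drawing of $G$ coincide with $\Gamma$ on $F$ and have at most $k$ crossings besides those of $\Gamma$?

## 3 Forbidding Geometric Crossing Patterns

Fix a possibly empty graph $F$, the *predrawn graph*. We consider drawings of colored supergraphs of $F$. Subdrawings always retain $F$, and the names of vertices outside $F$ are ignored.

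The *core* of a drawing is the subdrawing induced by $V(F)$ and the ends of all non-plain edges. A *geometric crossing pattern* is a drawing that equals its own core. It *occurs* in $\mathcal D$ if it is a subdrawing of $\mathcal D$, with the same points, curves and colors. For a set $\mathbb P$ of patterns, a drawing is *$\mathbb P$-free* if no member of $\mathbb P$ occurs in it. Let $\operatorname{cr}_{\mathbb P}(G)$ be the least number of singular points in a $\mathbb P$-free drawing of $G$, or $\infty$ if there is no such drawing.

**Theorem 3.** *For every graph $F$, every set $\mathbb P$ of geometric crossing patterns and every $k\in\mathbb N$, there is an $O(n^2)$-time algorithm that decides for a connected colored graph $G\supseteq F$ whether $\operatorname{cr}_{\mathbb P}(G)\le k$.*

**Remark 4.** Topological restrictions on crossings are a special case. Given a drawing of a connected graph with $k$ crossings, place a vertex on each crossing and four more around it, and apply Fáry's theorem. This gives a homeomorphic drawing with at most $5k$ singular points. So we use the budget $5k$, forbid all patterns with more than $k$ crossings, and forbid all homeomorphic copies of the obstructions. This applies, for instance, to fan-planarity and to pseudolinearity [3], the two drawing styles treated in [18].

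**Remark 5.** The main theorem of [18] concerns finite sets of topological patterns, subject to a degree bound on their embedded parts and a closure condition. Theorem 3 allows every set of patterns and sees their full geometry. It does not contain that theorem, however. The algorithm of [18] is uniform, accepts topological predrawings of unbounded size, and allows patterns that reach beyond the core.

We give the applications first.

**Corollary 6.** *For every fixed $k$, Rectilinear Crossing Number can be solved in time $O(n^2)$.*

*Proof.* Let $F$ be empty and let $\mathbb P$ consist of all patterns with a bend. Then $\operatorname{cr}_{\mathbb P}=\overline{\operatorname{cr}}$. This number is additive over components, so it suffices to run the algorithms for $0,\dots,k$ on each component. ∎

In particular, the problem is not W[1]-hard unless, for some constant $c$, cliques of every fixed size can be detected in time $O(n^c)$.

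**Corollary 7.** *For every fixed $k$ and $\Gamma$, Partially Predrawn Rectilinear Crossing Number can be solved in time $O(n^2)$. This remains true under any fixed combination of the following requirements: every edge has at most $c$ crossings; the drawing is fan-planar; no $c$ edges cross pairwise; all crossing angles lie in a prescribed set, such as $\{\pi/2\}$.*

*Proof.* Add the number of crossings of $\Gamma$ to $k$. Forbid every pattern that has a bend, draws $F$ differently from $\Gamma$, or violates a requirement. Each violation is witnessed by $F$ together with edges that are bent or cross one another, and hence by a pattern. ∎

For the rest of the paper we fix $F$, $\mathbb P$ and $k$. Constants may depend on them. An *instance* is a connected colored graph $G\supseteq F$. A drawing is *valid* if it is $\mathbb P$-free and has at most $k$ singular points. An edge that is non-plain in a subdrawing is non-plain in the whole drawing, so patterns occur only within the core. This gives the only two facts about $\mathbb P$ that we use.

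**Observation 8.** *Subdrawings of valid drawings are valid. A drawing is valid if its core is.*

## 4 Reducing Geometry to Rooted Minors

We first lift a straight-line drawing from a minor. Designated vertices must not move at all, since even a small move could bend an edge at a crossing or create a pattern.

**Lemma 9.** *Let $H$ be a triangulation with a crossing-free straight-line drawing, and let $(V_x)$ be a model of $H$ in a planar graph $T$. Let $R_0\subseteq\bigcup_x V_x$ contain at most one vertex of each branch set. Suppose that every $r\in R_0$ has neighbors in two branch sets other than its own. Then $T$ has a crossing-free straight-line drawing in which each $r\in R_0\cap V_x$ lies at the position of $x$.*

*Proof.* Add edges until $T$ is a triangulation, and enlarge the branch sets until they cover $V(T)$. We use induction on $|V(T)|$. If all branch sets are singletons, then $T=H$ because $H$ is maximal planar. Otherwise choose an edge $uv$ inside a branch set $V_x$, with $v\notin R_0$.

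*Case 1: $u$ and $v$ have exactly two common neighbors $a,b$.* Contract $v$ into $u$. The result is a triangulation satisfying the hypotheses, and we draw it by induction. The rays from $u$ through $a$ and $b$ divide the plane into two wedges. By uniqueness of the embedding, the neighbors of $v$ other than $u,a,b$ lie in the interior of one wedge $W$. The original neighbors of $u$ other than $v,a,b$ lie in the interior of the other.

Place $v$ on the bisector of $W$, very close to $u$, and restore the edges of $T$. The bisector divides $W$ into two convex wedges, each of angle less than $\pi$. Hence all edges at $v$ run in the interior of $W$, apart from their ends, and do not cross the other edges at $u$. If $v$ is close enough to $u$, they neither overlap each other nor cross any remaining edge. No other vertex has moved.

*Case 2: $u$ and $v$ have at least three common neighbors.* Then some triangle $uvw$ has vertices on both sides. Let $w\in V_y$, where possibly $y=x$. Since $H-\{x,y\}$ is connected, all branch sets other than $V_x$ and $V_y$ lie on one side of the triangle. Let $I$ be the set of vertices strictly on the other side. These vertices and all their neighbors belong to $V_x\cup V_y$, so $I\cap R_0=\emptyset$.

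The triangulation $T-I$, with the restricted branch sets, satisfies the hypotheses. Indeed, a path through $I$ can be shortcut along the triangle. Moreover, if $x\ne y$, every vertex of the triangle still has a neighbor in the other one of $V_x,V_y$. Draw $T-I$ by induction. The triangle $uvw$ bounds a face of this drawing.

Draw $T[I\cup\{u,v,w\}]$ by Fáry's theorem. If that face is bounded, make $uvw$ the outer face, and otherwise make it an inner face. An affine map that matches the two copies of $uvw$ combines the drawings. ∎

We need the following known rooted form of the Graph Minor Theorem and include its short derivation.

**Lemma 10.** *Let $\mathcal C$ be a class of triangulations, each with distinct roots $r_1,\dots,r_p$. There is a finite $\mathcal C_0\subseteq\mathcal C$ such that every member of $\mathcal C$ contains a rooted model of a member of $\mathcal C_0$.*

*Proof.* For $T\in\mathcal C$, obtain $\widehat T$ by gluing a clique on $4+i$ vertices to $T$ at $r_i$, for each $i$. By [24] there is a finite $\mathcal C_0$ such that each $\widehat T$ contains a model of some $\widehat H$ with $H\in\mathcal C_0$.

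A model of a 2-connected graph restricts to a model within one block, and the glued cliques are the only nonplanar blocks. By downward induction on $i$, the branch sets of the $i$-th clique of $\widehat H$ therefore contain exactly one vertex each of the $i$-th clique of $\widehat T$. The branch set of $r_i$ is also adjacent to a branch set disjoint from that clique, so it contains $r_i$. Hence the branch sets of the vertices of $H$ form a rooted model in $T$. ∎

A *template* $\tau$ consists of:

1. a valid drawing $\mathcal K$ of a graph $K$ that equals its own core;
2. a crossing-free straight-line drawing of a graph $K^+$, obtained from $\mathcal K^\times$ by attaching two short pendant edges to every vertex;
3. a crossing-free straight-line drawing of a triangulation $H$ that contains the drawing of $K^+$.

The vertices of $K^+$ are the *roots*. Suppose that $K$ is identified with an induced subgraph of $G$, respecting colors and fixing $F$. Put
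$$G^\tau=(G-E(K))\cup K^+,$$
where the vertices of $K^+$ outside $K$ are new. We say that $G$ *fits* $\tau$ at this subgraph if some planar supergraph $T$ of $G^\tau$ contains a rooted model of $H$. We call $T$ a *witness*. It may have any number of additional vertices. Note that plain edges of $\mathcal K$ remain edges of $G^\tau$, and that $G^\tau$ is connected if $G$ is.

**Theorem 11.** *A graph that fits a template has a valid drawing. Conversely, there is a finite set $\mathbb T$ of templates such that, whenever $\mathcal D$ is a valid drawing of a graph $G$, the graph $G$ fits a member of $\mathbb T$ at the subgraph drawn by the core of $\mathcal D$.*

*Proof.* Let $T$ be a witness. Every vertex of $\mathcal K^\times$ is adjacent to two other roots by its pendant edges. So Lemma 9 applies with $R_0=V(\mathcal K^\times)$. It gives a crossing-free straight-line drawing of $G^\tau$ that contains $\mathcal K^\times$ in its original position. Remove the pendant edges and undo the planarization. We obtain a drawing of $G$ that induces $\mathcal K$ on $V(K)$ and in which all other edges are plain. Its core is $\mathcal K$, so it is valid.

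For the converse, say that two templates have the same *type* if some isomorphism between their graphs $K^+$ restricts to an isomorphism between their colored graphs $K$ that fixes $F$. Since $|V(K^+)|\le 3(|V(F)|+5k)$, there are finitely many types. Within each type, identify the roots of all templates by such isomorphisms and apply Lemma 10 to the triangulations. Let $\mathbb T$ contain one template for each selected triangulation.

Now let $\mathcal D$ be valid, with core $\mathcal K$. In $\mathcal D^\times$, attach two short pendant edges to each vertex of $\mathcal K^\times$. Enclose the result in a large triangle and complete it to a straight-line triangulation $T$. Then $(\mathcal K,K^+,T)$ is itself a template. Thus $T$ contains a rooted model of the triangulation of some $\tau\in\mathbb T$ of the same type. The graph $G^\tau$ depends only on the type, so $T$ is a witness for $\tau$. ∎

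We fix $\mathbb T$ from now on. The remaining arguments are topological.

## 5 Bounding the Treewidth

We want to delete an edge deep inside a large crossing-free grid. The first step is to show that the model in a witness does not need the middle of such a grid.

**Lemma 12.** *There is a constant $\rho\ge3$ with the following property. Let $H$ be the triangulation of a template in $\mathbb T$, and let $T$ be a plane graph with a rooted model of $H$. Suppose that $T$ has a railed annulus with $\rho$ cycles and $\rho$ rails such that $\Delta_1$ contains no root. Then $T$ still has a rooted model of $H$ after deleting everything in the interior of $\Delta_\rho$.*

*Proof.* Choose an edge of $T$ for every edge of $H$. In each branch set, take a minimal tree containing its root, if any, and its ends of chosen edges. These trees and edges form a subdivision $M$ of a graph $M_0$, where roots and ends of chosen edges count as branch vertices. The graph $M_0$ has a rooted model of $H$, and it has at most $g$ vertices and edges for a constant $g$. Take $t$ and $m$ from Theorem 2.

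Consider a graph embedded in a disc with vertices $y_1,\dots,y_t$ on the boundary in this order. It has a model in every sufficiently large square grid in which the branch set of $y_j$ contains the $j$-th vertex of the top row. To see this, approximate the embedding in a fine grid with all $y_j$ on the top row, and use $t$ further rows to shift them to the left. Choose $N\ge\max(2t,3)$ so that the $N\times N$ grid works for all such graphs with at most $g+t$ vertices. Put $\rho=(g+1)(2m+1)+N$.

Among the first $g+1$ groups of $2m+1$ consecutive cycles, one spans a closed annulus with no branch vertex. Apply Theorem 2 there. We may then assume that, for some $i\le\rho-N$, the part of $M$ between $C_{i-1}$ and $C_{i+1}$ lies in $P_1\cup\dots\cup P_t$.

Pick $y_j\in P_j\cap C_i$ for $j\le t$. Some simple closed curve close to $C_i$ meets these $t$ rails exactly in the vertices $y_j$. It divides $M$ into an outer part, which contains all roots, and an inner part. Add any missing $y_j$ to the inner part, and suppress its subdivision vertices other than the $y_j$. The result $M'$ has at most $g+t$ vertices and is embedded in a disc as above.

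The cycles $C_{i+1},\dots,C_{i+N}$ and the rails $P_1,\dots,P_N$ form a model of the $N\times N$ grid. So they contain a model of $M'$ in which the branch set of $y_j$ contains $P_j\cap C_{i+1}$. Extend this branch set along $P_j$ to $y_j$. The extended model meets the outer part of $M$ only in the vertices $y_j$. Together they give a rooted model of $M_0$, and hence of $H$, that avoids the interior of $\Delta_\rho$. ∎

Put $\ell=(2k+1)(\rho+3)+1$.

**Lemma 13.** *Let $\mathcal D_0$ be any drawing of an instance $G$, viewed on the sphere. Suppose that its uncrossed edges contain a railed annulus with $\ell$ cycles and $\rho$ rails such that $\Delta_1$ contains no crossing and no vertex of $F$. Let $e$ be an edge of $C_\ell$. Then $G$ has a valid drawing if and only if $G-e$ has one.*

*Proof.* One direction is Observation 8. For the other, let $\mathcal D$ be a valid drawing of $G-e$. Divide $C_1,\dots,C_{\ell-1}$ into $2k+1$ groups of $\rho+3$ consecutive cycles. For one group $C_a,\dots,C_{b+1}$, where $b=a+\rho+1$, all edges that $\mathcal D_0$ draws in the closed annulus between $C_a$ and $C_{b+1}$ are plain in $\mathcal D$.

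*Cutting $G$ along a cycle.* Let $U_i$ be the set of vertices not in the interior of $\Delta_i$. Since $G$ is connected and $C_i$ is uncrossed in $\mathcal D_0$, the graph $G[U_i]$ is connected. The graph $G-U_b$ is plane in $\mathcal D_0$. Let $Q$ be its block containing $C_{b+1}$, let $f$ be the face of $Q$ containing $C_b$, and let $C$ be the cycle bounding $f$. Let $W$ be the vertex set of the component of $G-V(C)$ that contains $U_b$.

Let $G_1$ consist of $C$ and all edges with an end in $W$, and let $G_2=G-W$. Then $G=G_1\cup G_2$ and $G_1\cap G_2=C$. Every path in $G_2$ between two vertices of $C$ lies in the block $Q$. So each part of $G_2$ drawn in $f$ is attached to $C$ at a single vertex and can be moved to the other side of $C$. Thus $G_2$ has an embedding in which $C$ bounds a face.

*A witness for $G_1$.* In $\mathcal D_0$, the graph $G_1$ avoids the interior of $\Delta_{b+1}$. Hence $e\notin E(G_1)$, and $\mathcal D$ restricts to a valid drawing of $G_1$ whose core has all its vertices in $U_a$. By Theorem 11, $G_1$ fits some $\tau\in\mathbb T$ at a subgraph $K$ with $V(K)\subseteq U_a$. As $U_a\subseteq W$, this subgraph is also induced in $G$. Embed a witness $T\supseteq G_1^\tau$ on the sphere. It contains $C_a,\dots,C_b$ and the rails between them.

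For $a<i<b$, the cycles $C_{i-1}$ and $C_{i+1}$ lie on different sides of $C_i$ in $T$. Otherwise $C_i$ would bound a face of the graph formed by these three cycles and three rails between them. A new vertex in this face, joined to the three rails, would yield a planar graph with a $K_{3,3}$ minor.

So $C_{a+1},\dots,C_{b-1}$ are the cycles of a railed annulus in $T$, with discs $\Delta'_{a+1}\supset\dots\supset\Delta'_{b-1}$ that contain $C_b$ but not $C_a$. The connected graph $(G[U_a]-E(K))\cup K^+$ contains $C_a$ and all roots, and avoids $C_{a+1}$. Hence $\Delta'_{a+1}$ contains no root. By Lemma 12, we can choose the rooted model to avoid the interior of $\Delta'_{b-1}$.

*Inserting $G_2$.* The graph $G_1^\tau-V(C)$ is connected and $C$ has no chord in $G_1^\tau$, so $C$ bounds a face of $G_1^\tau$. A piece of a rail joins $C_b$ to $C$ and avoids $C_{b-1}$. Therefore this face lies in the interior of $\Delta'_{b-1}$. Delete the part of $T$ inside the face and embed $G_2$ there, discarding duplicate edges. The result is a planar supergraph of $G^\tau$ that retains the model. By Theorem 11, $G$ has a valid drawing. ∎

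**Lemma 14.** *There are a constant $w_0$ and an $O(n^2)$-time algorithm that either correctly rejects an instance or returns an equivalent instance of treewidth at most $w_0$ on the same vertex set.*

*Proof.* Use Theorem 1(a) to find a drawing $\mathcal D_0$ with at most $k$ crossings, and reject if there is none. Otherwise $G$ has $O(n)$ edges. Apply Theorem 1(b), with a sufficiently large constant radius, to the plane graph formed by the uncrossed edges. If it has treewidth at most $w$, then $G$ has treewidth at most $w_0=w+2k$.

Otherwise we obtain a large subdivided hexagonal grid. Its embedding on the sphere is unique, so it contains $4k+|V(F)|+1$ railed annuli with $\ell$ cycles, $\rho$ rails and pairwise disjoint discs $\Delta_1$. One of these discs contains no vertex of $F$ and no end of a crossed edge. As its boundary is uncrossed, it contains no crossing either.

Delete the edge given by Lemma 13 from $G$ and $\mathcal D_0$. The graph stays connected because the edge lies on a cycle. Repeat with the remaining drawing. There are $O(n)$ rounds, each taking linear time. ∎

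## 6 Solving Instances of Bounded Treewidth

We now shrink the instance at small separators. There are two cases, depending on whether the separator leaves many components or few.

### 6.1 Removing Parallel Components

**Lemma 15.** *Let $G$ be an instance and let $V(F)\subseteq X\subseteq V(G)$. Given at least $4k+3$ components of $G-X$ with the same neighborhood $Y$, we can in linear time either correctly reject $G$ or delete one of these components to obtain an equivalent instance.*

*Proof.* For each given component $Q$, let $J_Q$ be the graph formed by the edges with an end in $Q$. Call $Q$ *flat* if $|Y|\le2$ and $J_Q$ is planar after making $Y$ a clique.

In a valid drawing, at least $2k+3$ of the graphs $J_Q$ have only plain edges. Then $|Y|\le2$, since otherwise three of them would contain a $K_{3,3}$ minor. Each of these components is flat, because another one supplies a path between the vertices of $Y$. So we reject if fewer than $2k+3$ components are flat.

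Otherwise we delete a flat component $Q_0$. If $Y=\{u,v\}$, we choose it so that the distance between $u$ and $v$ in $J_{Q_0}$ is largest. The graph $G-Q_0$ is connected, and it has a valid drawing if $G$ does. Conversely, suppose that it has a valid drawing $\mathcal D$. If $|Y|=1$, gluing $J_{Q_0}$ to a witness for $G-Q_0$ gives a witness for $G$.

Now let $Y=\{u,v\}$. Choose a flat $Q_1\ne Q_0$ such that all edges of $J_{Q_1}$ are plain in $\mathcal D$. Let $P=up_1\dots p_{d-1}v$ be a shortest $u$–$v$ path in $J_{Q_1}$, and note that $d\ge2$. Put $J=J_{Q_0}\cup J_{Q_1}$. Then $J+uv$ is planar, and $u$ and $v$ have distance $d$ in $J$.

Obtain $G'$ from $G$ by replacing $J$ with $P$. The restriction of $\mathcal D$ to $G'$ is valid and has no $p_i$ in its core. So $G'$ has a plane witness $T$, for some $\tau\in\mathbb T$, in which no $p_i$ is a root. Cut the sphere open along $P$. This splits each $p_i$ into two new vertices $p_i'$ and $p_i''$ and creates a disc bounded by two $u$–$v$ paths of length $d$. Embed $J$ in this disc, meeting the boundary only in $u$ and $v$.

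Next we triangulate the disc without bringing $u$ and $v$ closer. In a face with boundary walk $x_1\dots x_q$, draw a new cycle $z_1\dots z_q$ and join $z_i$ to $x_i$ and $x_{i+1}$, with indices modulo $q$. The map $z_i\mapsto x_i$ sends edges to edges or single vertices, so distances between old vertices do not change. Do this $d$ times in each face, always inside the latest cycle. Then join a new central vertex to all vertices of the last cycle. A $u$–$v$ path through a central vertex is longer than $d$. Hence $u$ and $v$ have distance $d$ in the resulting triangulated disc $L$.

Let $Z$ be a vertex set separating $\{p_1',\dots,p_{d-1}'\}$ from $\{p_1'',\dots,p_{d-1}''\}$ in $L-\{u,v\}$. By the Hex lemma for triangulated discs, $L$ has a $u$–$v$ path with all inner vertices in $Z$. Thus $|Z|\ge d-1$. By Menger's theorem, $L-\{u,v\}$ contains $d-1$ disjoint paths between the two sets. By planarity they join $p_i'$ to $p_i''$ for each $i$.

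Contracting these paths and deleting the rest of the interior of the disc recovers $T$. The plane graph we have built therefore contains the rooted model. It also contains $G^\tau$, so it is a witness for $G$. ∎

### 6.2 Extending Separations to Witnesses

Put $\omega=w_0+1+|V(F)|$ and $\beta=2^\omega(4k+2)$. A *split* of an instance $G$ is a pair $(A,B)$ of subgraphs with union $G$ such that $X=V(A)\cap V(B)$ has the following properties:

- $V(F)\subseteq X$ and $|X|\le\omega$;
- $X$ is independent in $B$;
- $G-X$ has at most $\beta$ components.

**Lemma 16.** *There is a constant $s$ with the following property. If a yes-instance $G$ has a split $(A,B)$, then it fits some $\tau\in\mathbb T$ with a witness $T_A\cup T_B$ such that*
$$(A-E(K))\cup K^+\subseteq T_A,\qquad B-E(K)\subseteq T_B,$$
*and $S=V(T_A)\cap V(T_B)$ has at most $s$ vertices and contains $X$ and all roots.*

*Proof.* We may assume that $G$ has an edge. Embed a witness for some $\tau\in\mathbb T$, and fix the resulting embedding of the connected graph $G^\tau$. Call its edges in $E(B)\setminus E(K)$ *blue* and its other edges *red*. A corner between two consecutive edges at a vertex is *mixed* if one of them is blue and the other red.

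*There are few mixed corners.* At a vertex outside $X$, every mixed corner involves an edge of $K^+$. This accounts for at most $4|E(K^+)|$ corners.

Let $x\in X$. If an edge of $G-E(K)$ joins $x$ to a component of $(G-E(K))-X$, label the edge with that component. Give each other edge of $G^\tau$ at $x$ a label of its own. There are at most $\lambda=\beta+|E(K)|+\omega+|E(K^+)|$ labels, and edges with the same label are both blue or both red. Two labels cannot appear around $x$ in the order $Q,Q',Q,Q'$, since this would give two cycles that meet only in $x$ and cross there. So each pair of labels is consecutive at most twice, and $x$ has at most $\lambda^2$ mixed corners.

*Separating blue from red.* Every face of $G^\tau$ is an open disc. In each face with a mixed corner, choose a point and join it to all mixed corners of that face by internally disjoint *arcs*. The number of arcs is bounded by a constant. They cut the faces into *regions*. The edges of $G^\tau$ along the boundary of a region are all blue or all red, and we call the region blue or red accordingly.

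Consider the plane witnesses that extend our embedding of $G^\tau$ and meet the arcs only in vertices. One exists: put the arcs in general position and subdivide the edges they cross, none of which belongs to $G^\tau$. Choose such a witness $T$ with as few vertices on the arcs as possible.

Put $N=4\rho+1$, and suppose that the interior of some arc contains $N$ consecutive vertices of $T$. Stretch each of them into a path of $N$ vertices that meets the arc only in its middle vertex. Its two ends take over the edges on the two sides of the arc. Add edges so that these paths become the rows of an $N\times N$ grid, drawing the edges of the middle column slightly beside the arc. Since $T$ is a rooted minor of the new graph, this is again a witness.

The disc of the grid lies in a face of $G^\tau$ and so contains no root. The $\rho$ outermost cycles of the grid, with the top parts of columns $\rho+1,\dots,2\rho$, form a railed annulus around its central vertex. By Lemma 12 we can delete that vertex. This leaves fewer vertices on the arcs than $T$ has, a contradiction.

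Let $S$ consist of $X$, the roots and the vertices of $T$ on the arcs. Its size is bounded by a constant. Every edge of $T$ outside $G^\tau$ lies in one region and takes its color. A vertex outside $S$ lies in a region or is a vertex of $G^\tau$ without mixed corners. In both cases all its edges have the same color. Moreover, every vertex of $B$ outside $S$ has a blue edge, and every vertex of $A$ outside $S$ has a red one.

Let $T_B$ consist of $S$ and the blue edges with their ends. Let $T_A$ consist of $S$, the red edges and all remaining vertices. These graphs have the stated properties. ∎

### 6.3 Replacing One Side of a Split

Let $h\ge6$ bound the number of vertices of the triangulations in $\mathbb T$. Let $S$ be a sequence of at most $s$ distinct vertices of a graph $J$. Take at most $h+s$ disjoint connected vertex sets in $J$ that together contain $S$. Their *trace* lists which pairs of sets are adjacent and which set contains each entry of $S$. The *folio* of $(J,S)$ is the set of all traces.

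Suppose that another graph is glued to $J$ along $S$. Replacing $(J,S)$ by a pair with the same folio preserves all minors with at most $h$ vertices, unrooted or rooted within $S$. Indeed, intersect the branch sets with $J$, take the components, and add the unused vertices of $S$ as singletons. Each resulting set meets $S$ or is a whole branch set, so there are at most $h+s$ of them. They can be exchanged for sets with the same trace.

A *piece* $(B,X)$ is a colored graph $B$ with an ordered independent set $X$ of at most $\omega$ vertices, beginning with $V(F)$ in a fixed order. We require that $B-X$ has at most $\beta$ components, and that $B-V(F)$ has a tree decomposition of width at most $w_0$ with $X\setminus V(F)$ in one bag.

A *completion* of the piece is a triple $(T_B,S,E_0)$. Here $S$ is a sequence of at most $s$ distinct vertices of the graph $T_B$ that begins with $X$, the set $E_0\subseteq E(B)$ consists of edges with both ends in $S$, and $B-E_0\subseteq T_B$. Its *record* consists of:

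- the folio of $(T_B,S)$;
- the positions of $S$ occupied by vertices of $B$;
- the colored graph that $B$ induces on these positions, with $E_0$ marked.

The *signature* of a piece consists of the set of records of its completions, the colors on $X$, the partition of $X$ by the components of $B$, and the numbers of components of $B$ and of $B-X$. There are only finitely many signatures.

**Lemma 17.** *Let $(A,B)$ be a split of an instance $G$. Let $(B,X)$ and $(B^*,X)$ be pieces with the same signature, and obtain $G^*$ by gluing $B^*$ to $A$ along $X$. Then $G^*$ is an instance equivalent to $G$.*

*Proof.* The data on components ensure that $G^*$ is connected and that $(A,B^*)$ is a split of it. By symmetry, it suffices to show that $G^*$ is a yes-instance if $G$ is.

Take $\tau$, $T_A$, $T_B$ and $S$ from Lemma 16, and order $S$ with $X$ first. Then $(T_B,S,E(K)\cap E(B))$ is a completion of $(B,X)$. Choose a completion $(T_{B^*},S^*,E_0^*)$ of $(B^*,X)$ with the same record. Glue $T_{B^*}$ to $T_A$ by identifying $S^*$ with $S$, and call the result $T^*$. By equality of the folios, $T^*$ has no $K_5$ or $K_{3,3}$ minor and has a rooted model of $H$.

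The vertices of $B^*$ occupy the same positions of $S$ as those of $B$. So none of them is identified with a vertex of $A-X$ or of $K^+-V(K)$. The graphs $G$ and $G^*$ induce the same colored graph on their vertices in $S$. Hence $K$ is an induced subgraph of $G^*$, and its edges in $B^*$ are exactly $E_0^*$. Therefore
$$(G^*)^\tau=(A-E(K))\cup K^+\cup(B^*-E_0^*)\subseteq T^*,$$
and $T^*$ is a witness for $G^*$. ∎

*Proof of Theorem 3.* Fix a representative piece for every signature that occurs. Let $\mu$ bound the number of vertices outside $X$ in these representatives. The algorithm contains two finite tables. One gives the representative of each piece with at most $2\mu+1$ vertices outside $X$. The other gives the answer for each instance with at most $\mu+|V(F)|$ vertices.

First apply Lemma 14. From then on we maintain that $G-V(F)$ has treewidth at most $w_0$. While this graph has more than $\mu$ vertices, we do the following.

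Compute a nice tree decomposition of $G-V(F)$ of width at most $w_0$, with empty root and leaf bags, in linear time [7]. For a node $z$, let $U_z$ be the set of vertices that appear below $z$ but not in its bag. Choose a lowest node $z$ with $|U_z|>\mu$. Then $|U_z|\le2\mu+1$. Let $X$ be the union of $V(F)$ and the bag of $z$.

If $G-X$ has more than $\beta$ components, then at least $4k+3$ of them have the same neighborhood, and we apply Lemma 15.

Otherwise let $A=G-U_z$, and let $B$ consist of $X\cup U_z$ and the edges with an end in $U_z$. Then $(A,B)$ is a split and $(B,X)$ is a piece. Replace the piece by its representative. By Lemma 17 the new instance is equivalent. The treewidth bound is maintained, because after removing $V(F)$ both sides have decompositions of width at most $w_0$ with $X\setminus V(F)$ in one bag.

Each round takes $O(n)$ time and either rejects or lowers the number of vertices. After at most $n$ rounds we look up the answer. ∎

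## 7 Conclusion

We have shown that crossing numbers defined by forbidden patterns remain tractable when the patterns are geometric. In particular, $\overline{\operatorname{cr}}(G)\le k$ can be decided in quadratic time for every fixed $k$.

Our proof gives no bound on the size of the templates. Is there a computable bound for the rectilinear crossing number, and does the problem have a uniform FPT algorithm? We also leave open whether linear time is possible, as it is in the topological setting [9, 19]. Finally, one would like to combine geometric patterns with the large topological predrawings of [17, 18]. The parameter would then have to include the predrawn crossings, since deciding whether a given drawing can be straightened is already hard in general.
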